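# Arithmetic Gevrey series of order zero in several variables.

Claude

*Autonomous unpublished manuscript*

# Lifting and finiteness theorems

## Introduction

André ends [A2] with a list of questions, the first of which (7.4 a) is the passage to several variables. This article deals with the Diophantine side of that question for series of order 0, that is, for $G$-functions. Three facts set the problem.

The first is that the one-variable theory is in good shape. By the work of Siegel [S], Galochkin [G], Bombieri [Bo], the Chudnovskys [CC] and André [A1], a relation of degree $\delta$ between values of $G$-functions, at an algebraic point close enough to the origin, comes from a functional relation unless the point has height bounded by a power of $\delta$. This contains Bombieri's "Hasse principle".

The second is that $G$-functions of several variables abound, and that their differential equations are understood [AB], [DV].

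The third is that both obvious approaches to their values fail. If we restrict to the line joining the origin to a point $\xi$, the coefficients grow with the height of $\xi$, and Bombieri's inequality in general becomes empty. If we run Siegel's construction in $k$ variables, the order of vanishing is only the $k$-th root of the number of unknowns, which is too little. The general results known to me rest on the one-variable theorem (see for instance [BBU]), or concern a relation fixed in advance [CZ]. Particular functions at several points have been treated by other means [DHK], [CDT].

We shall prove the general theorem in any number of variables, with polynomial bounds. We shall also allow the origin to be replaced by a subvariety.

Let $K_0$ be a number field, and let $h$ denote the absolute logarithmic height (1.1). A series $\sum a_nz^n\in K_0[[z_1,\dots,z_l]]$ is a *$G$-series* if the family $(a_n)_{|n|\le T}$ has height $O(T)$. Consider, on $X=\{q\ne0\}\subset\mathbb A^k$, an integrable system
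$$(\Sigma)\qquad \partial y/\partial x_i=A_iy,\qquad qA_i\in M_\mu(K_0[x]),\quad 1\le i\le k.$$
Define polynomial matrices $P_a$, for $a\in\mathbb N^k$, by $\frac{q^{|a|}}{a!}\partial^ay=P_ay$. We call $(\Sigma)$ a *$G$-system* if the coefficients of the $P_a$ with $|a|\le T$ form a family of height $O(T)$. This is Galochkin's condition.

Fix a $G$-system, a vector $F$ of $\mu$ $G$-series, and a morphism $\varphi:X\to\mathbb A^l$ over $K_0$. For a place $v$, let $R_v$ be the minimum of $1$ and the $v$-adic radius of convergence of $F$. *We assume that $f=F\circ\varphi$ solves $(\Sigma)$ wherever $|\varphi|_v<R_v$.* The basic case is $\varphi=\mathrm{id}$.

Let $K\supset K_0$ be a number field, $\xi\in X(K)$, and $S$ a set of places of $K$. The proximity of $\xi$ to the centre $\{\varphi=0\}$ is measured by
$$m_S(\xi)=\sum_{v\in S}d_v\log\frac{R_v}{|\varphi(\xi)|_v},\qquad d_v=\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}.$$

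A subvariety $V$ through $\xi$ has *complexity $\le N$* if it arises as follows. Choose a subset $t$ of the coordinates. For every other coordinate $x_i$, choose $\Phi_i\in K[t,x_i]$ of degree and height $\le N$, with $\Phi_i(\xi)=0$ and $\frac{\partial\Phi_i}{\partial x_i}(\xi)\ne0$. Then $V$ is the component through $\xi$ of the zero set of the $\Phi_i$. It has local coordinates $u=t-t(\xi)$.

Let $Q\in K[y_1,\dots,y_\mu]$ be a form. The relation $Q(f(\xi))=0$ *lifts along $V$ at $v$* if there is a form $\tilde Q$ of the same degree, with coefficients in $K[[u]]$ algebraic over $K(t)$, such that $\tilde Q|_{u=0}=Q$ and $\tilde Q(f|_V)=0$ in $K_v[[u]]$. Inhomogeneous relations are covered by adjoining the function $1$.

**LIFTING THEOREM.** *There is a constant $c$, depending only on $(\Sigma,F,\varphi)$, with the following property. Let $\xi\in X(K)$ with $\varphi(\xi)\neq0$, and let $Q\ne0$ be a form of degree $\delta\ge1$ over $K$. Suppose that $|\varphi(\xi)|_v<R_v$ and $Q(f(\xi))=0$ in $K_v$ for every $v\in S$, and that $m_S(\xi)\ge\varepsilon h(\xi)$ with $0<\varepsilon\le1$. Then one of the following holds:*

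i) *$h(\xi)\le(2\delta/\varepsilon)^c$;*

ii) *the relation lifts, at some $v\in S$, along a subvariety of positive dimension and of complexity $\le(2\delta/\varepsilon)^c$.*

The bounds do not depend on $K$, on $S$, or on the coefficients of $Q$. If $S$ consists of all places with $|\varphi(\xi)|_v<R_v$, this is a Hasse principle in several variables. For points of bounded degree only finitely many subvarieties can occur, which gives:

**FINITENESS THEOREM.** *Let $g_1,\dots,g_m\in K_0[[x_1,\dots,x_k]]$ be holonomic $G$-series, algebraically independent over $K_0(x)$. For all $\delta,d\ge1$ and $\varepsilon>0$ there is a hypersurface $H\subset\mathbb A^k$ with the following property. Let $[K:\mathbb Q]\le d$, let $v$ be any place of $K$, and let $\xi\in K^k\setminus H$ satisfy $|\xi|_v\le e^{-\varepsilon h(\xi)}$. Then $g_1(\xi),\dots,g_m(\xi)\in K_v$ satisfy no polynomial relation of degree $\le\delta$ over $K$.*

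Taking the diagonal of $X\times X$ as centre lets the base point move, with height as large as that of the point of evaluation. Choose an integer $\kappa$ with $\deg P_a\le\kappa|a|$. Parallel transport from $\xi$ to $\xi'$ is given by
$$Y(\xi,\xi')=\sum_aP_a(\xi)\Big(\frac{\xi'-\xi}{q(\xi)}\Big)^a .$$

**TWO-POINT THEOREM.** *Let $(\Sigma)$ be a $G$-system whose differential Galois group contains $SL_\mu$. For all $\delta,d,\varepsilon$ there is a hypersurface $H\subset\mathbb A^{2k}$ with the following property. If $[K:\mathbb Q]\le d$, $(\xi,\xi')\in X(K)^2\setminus H$ and*
$$|\xi'-\xi|_v\max(1,|\xi|_v)^\kappa\,|q(\xi)|_v^{-1}\le e^{-\varepsilon h(\xi,\xi')},$$
*then the entries of $Y(\xi,\xi')\in M_\mu(K_v)$ satisfy no homogeneous relation of degree $\delta$ over $K$.*

As an example, take
$$g(x_1,x_2)=\sum_{i,j\ge0}\binom{i+j}{i}^3x_1^ix_2^j .$$
This series is transcendental, because the coefficients of $g(x,x)$ grow like a constant times $8^n/n$. Fix $\delta$ and $\varepsilon$. Then, outside one plane curve, the real number $g(a/n,b/n)$ is not algebraic of degree $\le\delta$ when the integers $a,b$ satisfy $|a|,|b|\le n^{1-\varepsilon}$. The same holds for the $p$-adic number $g(a,b)$ when $a$ and $b$ are divisible by a power of $p$ exceeding $\max(|a|,|b|)^\varepsilon$. The curve does not depend on $p$.

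The proof transports the relation $Q$ by the adjoint system, and works in the algebra generated by the coefficients of the transported relation. There $f$ defines a hyperplane section, which in large degree occupies an arbitrarily small proportion of the algebra. This absorbs the $k$-th root. The use of such Hilbert function counts, and the form of the conclusion, come from the work of André [A3] and Beukers [Be] on $E$-functions. The zero estimate combines Shidlovskii's lemma with a simple case of Faltings' product theorem.

Like their one-variable models, these theorems concern relations of bounded degree and do not give transcendence. A proof of the period conjecture was announced in December 2026 [O]; I know it only through [X], and do not use it. It concerns complex periods, whereas the theorems above hold at all places and assume no geometric origin.

### Plan

1. Heights, $G$-series and $G$-systems (compendium)
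2. Two multiplicity lemmas
3. Transport of a relation
4. The auxiliary function. Proof of 3.1.1
5. Lifting and finiteness

## 1. Heights, $G$-series and $G$-systems (compendium)

**1.1.** Absolute values extend the usual or $p$-adic ones of $\mathbb Q$. For a vector or a polynomial, $|\cdot|_v$ is the maximum over the coefficients. For a finite family $a$, put $h(a)=\sum d_v\log\max(1,|a|_v)$.

The *height* of a nonzero polynomial, or vector of polynomials, is $h^*(P)=\sum d_v\log|P|_v\ge0$. It equals the height of the family of coefficients when one of them is $1$.

We write $2_v=2$ if $v$ is archimedean and $2_v=1$ otherwise. The letters $c,c',c_1,\dots$ denote constants depending only on $(\Sigma,F,\varphi)$. Unnumbered constants may change from line to line.

**1.2.** The definition of a $G$-series gives $d_v\log(1/R_v)\le c$ for every $K$ and $v$.

For a monomial $F^\alpha$ in the components of $F$, let $(F^\alpha)_{<T}$ be the sum of its terms of degree $<T$. Each of its coefficients is a sum of at most $T^{l|\alpha|}$ products of $|\alpha|$ coefficients of $F$. Hence the coefficients of all the $(F^\alpha)_{<T}$ with $|\alpha|\le A$ form a family of height $\le cAT$.

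For every formal solution $y$ of $(\Sigma)$ at a point $\xi\in X$, Taylor's formula gives
$$(1.2.1)\qquad y(\xi)=\sum_aP_a(x)\Big(\frac{\xi-x}{q(x)}\Big)^ay(x).$$

**1.3.** We quote three results.

a) *Siegel's lemma* [BG, 2.9]. Consider at most $M/2$ homogeneous linear equations over $K$ in $M$ unknowns, whose coefficients form a family of height $\le B$. They have a nonzero solution with $h^*\le B+\log M+C_K$, where $C_K$ depends only on $K$.

b) *Neat subgroups* [R, 6.11]. A finitely generated subgroup of $GL_\mu(\mathbb C)$ has a subgroup of finite index in which the eigenvalues of each element $g$ generate a torsion-free group. For such $g$, the Zariski closure of $\langle g\rangle$ is connected.

c) *Chudnovsky's theorem in several variables* [DV]. Suppose that an integrable system over $K_0(x)$ has a solution whose components are $G$-series, linearly independent over $K_0(x)$. Then it is a $G$-system. We use this only in 5.2.

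## 2. Two multiplicity lemmas

Let $t=(t_1,\dots,t_s)$, $\tau\in K^s$, $u=t-\tau$ and $\Omega=\operatorname{Frac}K[[u]]$. The order of vanishing at $\tau$ extends to a valuation $\operatorname{ord}$ on $\Omega$. Each $\partial_j=\partial/\partial t_j$ lowers it by at most $1$.

**2.1.** For $0\ne P\in K[t]$, define $h_M(P)$ like $h^*(P)$, but with the Mahler measure at the archimedean places. Then $h_M\ge0$ and $|h_M(P)-h^*(P)|\le\sum_j\deg_{t_j}P$. The *size*
$$\sigma(P)=h_M(P)+\sum_j\deg_{t_j}P$$
is additive on products, and bounds both the degree and the height.

The following is a form of the one-factor case of the product theorem [F].

**LEMMA 2.1.1.** *Let $A\ge2$, and let $\Delta\in K[t]$ be nonconstant with $\operatorname{ord}\Delta\ge\sigma(\Delta)/A$. Then $\tau$ is a zero of a nonzero polynomial in $K[t]$ of size $\le A^{C}$, where $C$ depends only on $s$.*

*Proof.* We use induction on $s$. By additivity, some irreducible factor $P$ of $\Delta$ has order $m\ge\sigma(P)/A>0$. If $m=1$, then $P$ will do. This is always the case when $s=1$.

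Suppose $m\ge2$, and say $n=\deg_{t_s}P\ge1$. Let $\Delta'$ be the resultant of $P$ and $\partial_sP$ with respect to $t_s$, both being given formal degree $n$. It is nonzero. Expanding the Sylvester determinant gives $\sigma(\Delta')\le C'n\,\sigma(P)$, with $C'$ depending only on $s$.

Now write this determinant in powers of $u_s$. Both polynomials have order $\ge m/2$. So all entries in the column belonging to $u_s^i$, for $0\le i<2n$, have order $\ge m/2-i$. Since $m\ge n/A$, at least $\min(2n,m/4)\ge n/(4A)$ columns have $i\le m/4$. Therefore
$$\operatorname{ord}\Delta'\ge\frac{mn}{16A}\ge\frac{\sigma(\Delta')}{16C'A^2}.$$
The first inequality shows that $\Delta'$ is nonconstant, and the induction hypothesis applies. ∎

**2.2.** We shall twice use the following remark. A subspace of $\Omega^e$ stable under all the $\partial_j$ has a basis in $K^e$. Indeed, the derivatives of its reduced echelon basis have zero pivot coordinates, so they vanish.

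The next lemma adapts Shidlovskii's argument [Sh, Ch. 3].

**LEMMA 2.2.1.** *Let $g$ be a column of $e$ elements of $\Omega$, linearly independent over $K(t)$, whose span is stable under the $\partial_j$. There is $b=b(g)$ such that, for every nonzero row $p\in K[t]^e$, some nonzero $\Delta\in K[t]$ satisfies*
$$\deg\Delta\le e\deg p+b,\qquad h^*(\Delta)\le e\,h^*(p)+b\log(\deg p+2),\qquad\operatorname{ord}\Delta\ge\operatorname{ord}(pg)-b.$$

*Proof.* Write $\partial_jg=B_jg$, and let $q_0$ be a common denominator of the $B_j$. Put $\nabla_jp=\partial_jp+pB_j$, so that $(\nabla_jp)g=\partial_j(pg)$. The $\nabla_j$ commute.

The $K(t)$-span $\mathcal N$ of all the $\nabla^ap$ is already spanned by those with $|a|<e$. Choose a basis of $\mathcal N$ among the polynomial rows $q_0^e\nabla^ap$ with $|a|<e$, and let $\Delta$ be a nonzero maximal minor of this basis. The first two bounds follow.

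Let $w$ be the first vector of the basis of $\mathcal N$ which is the identity on the columns of that minor. By Cramer's rule, $\Delta w$ is a $K[t]$-combination of the chosen rows. Hence
$$\operatorname{ord}\Delta+\operatorname{ord}(wg)\ge\operatorname{ord}(pg)-e.$$
It remains to bound $\operatorname{ord}(wg)$ independently of $p$.

Let $U$ be a formal fundamental matrix of $\partial_jU=B_jU$ at a point of $K^s$ where $q_0\neq0$. By the remark, $\mathcal N$ is spanned, after extension of scalars, by the rows of $HU^{-1}$ for a constant matrix $H$. So the coordinates of $w$ are quotients of elements of a fixed finite-dimensional $K$-space, namely the span of the minors of $U^{-1}$.

Express the elements of this space in a basis of its $K(t)$-span. One sees that those quotients which are rational functions have bounded degree. Thus $wg$, multiplied by a nonzero polynomial, is a nonzero element of a fixed finite-dimensional $K$-subspace of $\Omega$. Such elements have bounded order. ∎

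## 3. Transport of a relation

**3.1.** We keep the hypotheses of the lifting theorem, and write $h=h(\xi)$. The theorem will follow by iterating one step.

**PROPOSITION 3.1.1.** *There is a constant $c_1\ge1$ with the following property. Let $N\ge2\delta/\varepsilon$, and let $V$ be a subvariety through $\xi$ of complexity $\le N$, with free coordinates $t=(t_1,\dots,t_s)$, $s\ge1$. Suppose that $h\ge N^{c_1}$ and that the relation lifts along $V$ at no place of $S$. Then $\tau=t(\xi)$ is a zero of a nonzero polynomial in $K[t]$ of degree and height $\le N^{c_1}$.*

The proof occupies §§3 and 4. We write $A\prec B$ for $A\le N^cB$. Since $N\ge2$, this notation absorbs constant factors. We normalize each $\Phi_i$ to have a coefficient equal to $1$.

**3.2.** Let $x(u)\in K[[u]]^k$ be the parametrization of $V$ at $\xi$, and put
$$Z=\sum_aP_a(x(u))\Big(\frac{\xi-x(u)}{q(x(u))}\Big)^a\in GL_\mu(K[[u]]).$$
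By (1.2.1), $Z$ is the inverse of the fundamental matrix normalized at $\xi$, restricted to $V$. Let $\mathcal A$ be the algebraic closure of $K(t)$ in the field $\mathcal P=K(x(u),Z)\subset\Omega$. Both fields are stable under the $\partial_j$, and $Z^{-1}\partial_jZ$ has entries in $\mathcal A$.

**LEMMA 3.2.1.** $[\mathcal A:K(t)]\prec1$.

*Proof.* Embed $K$ in $\mathbb C$. The monodromy group $\Gamma$ of $(\Sigma)$ is finitely generated. Up to conjugacy it depends only on the embedding of $K_0$. So it has a subgroup $\Gamma_0$ of index $\le c$ as in 1.3 b).

Continuation along a loop in the smooth part of $V\cap X$ fixes $x$ and replaces $Z$ by $gZ$, with $g\in\Gamma$. Let $a=G_1(x,Z)/G_2(x,Z)$ lie in $\mathcal A$, where $G_1,G_2$ are polynomials, and suppose $g\in\Gamma_0$. Since $a$ is algebraic, some power $g^j$ with $j\ge1$ fixes it.

The condition $G_1(x,g'Z)=a\,G_2(x,g'Z)$ is Zariski closed in $g'$, and it holds on $\langle g^j\rangle$. By connectedness, the closure of $\langle g^j\rangle$ contains $g$. So $g$ fixes $a$.

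It follows that $a$ has at most $c$ branches over $V$, hence degree $\le cN^k$ over $\mathbb C(t)$. Since $\Omega$ and $\mathbb C$ are linearly disjoint over $K$, the same bound holds over $K(t)$. We conclude by the primitive element theorem. ∎

**3.3.** Let $y^{\beta_1},\dots,y^{\beta_r}$ be the monomials of degree $\delta$, so that $r\prec1$. The *transported relation* is
$$Q(Zy)=\sum_{j=1}^r\Lambda_j\,y^{\beta_j},\qquad\Lambda_j\in K[[u]].$$
For $v\in S$, let $f_v\in K_v[[u]]^\mu$ be the expansion of $f$ along $V$, and let $\Omega_v=\operatorname{Frac}K_v[[u]]$. Since $Zf_v=f(\xi)$, we have
$$(3.3.1)\qquad\sum_j\Lambda_jf_v^{\beta_j}=0.$$

Let $\mathcal B_D\subset\mathcal P$ be the $\mathcal A$-span of the monomials of degree $D$ in the $\Lambda_j$, and let $n_D$ be its dimension. Below, a "polynomial in $Z$" is a polynomial over $K$ in the entries of $Z$.

**LEMMA 3.3.2.** *Let $D\ge1$ and $n=n_D$.*

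i) *One has $n\le(\delta D+1)^{\mu^2}$ and $n-n_{D-1}\le rn/D$.*

ii) *The space $\mathcal B_D$ is stable under the $\partial_j$. It has a basis of monomials $m_1,\dots,m_n$, and there is a unit $\theta$ of $K[[u]]$, with the following property. If $\pi\in\mathcal A$ is any coordinate of a monomial of degree $D$ in this basis, then $\theta$ and $\theta\pi$ are polynomials in $Z$ of degree $\le\delta Dn$.*

*Proof.* i) The monomials are polynomials in $Z$ of degree $\delta D$, which gives the first bound.

The second is a classical count. Take the standard monomials, for some term order, of the homogeneous ideal of $(\Lambda_j)$ over $\mathcal A$. There are $n_D$ of them in degree $D$, and every divisor of a standard monomial is standard. Summing over their exponents $a$ in degree $D$ and $b$ in degree $D-1$, we get
$$Dn_D=\sum_a\sum_ja_j\le\sum_b\sum_j(b_j+1)=(D+r-1)n_{D-1}.$$

ii) The row of all monomials of degree $D$ has the form $\lambda Z_D$. Here $\lambda$ is constant, and $Z_D$ is the image of $Z$ under a polynomial representation of degree $\delta D$. Thus $\partial_jZ_D=Z_DB_j$, where $B_j$ has entries in $\mathcal A$. This proves stability.

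Let $I$ be the space of columns $w$ over $\mathcal A$ with $\lambda Z_Dw=0$. It is stable under $w\mapsto\partial_jw+B_jw$. So the $\Omega$-span of $Z_DI$ is stable under the $\partial_j$. By the remark in 2.2, $I\otimes\Omega=\ker(HZ_D)$ for a constant matrix $H$ with $n$ independent rows.

Choose $n$ columns on which $H=HZ_D(0)$ is invertible. Let $m_1,\dots,m_n$ be the corresponding monomials, and let $\theta$ be the corresponding minor of $HZ_D$. The coordinates $\pi$ are the entries of the projection onto these $n$ coordinates along $I$. By Cramer's rule, each $\theta\pi$ is zero or, up to sign, a maximal minor of $HZ_D$. ∎

**3.4.** We now use the hypothesis that the relation does not lift.

**LEMMA 3.4.1.** *For $v\in S$, put $\ell_v=\sum_j\Lambda_j\otimes f_v^{\beta_j}\in\mathcal B_1\otimes_{\mathcal A}\Omega_v$. Multiplication by $\ell_v$ maps $\mathcal B_{D-1}\otimes_{\mathcal A}\Omega_v$ injectively into $\mathcal B_D\otimes_{\mathcal A}\Omega_v$.*

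*Proof.* The extension $\mathcal P/\mathcal A$ is regular. So the graded algebra $\bigoplus_D\mathcal B_D$ remains a domain after any extension of $\mathcal A$. It therefore suffices to show that $\ell_v\ne0$.

Apply 3.3.2 with $D=1$, and write $\Lambda_j=\sum_i\pi_{ij}m_i$ with $\pi_{ij}\in\mathcal A\cap K[[u]]$. If $\ell_v=0$, then $\sum_j\pi_{ij}f_v^{\beta_j}=0$ for every $i$. The form
$$\tilde Q=\sum_{i,j}m_i(0)\,\pi_{ij}(u)\,y^{\beta_j}$$
then vanishes at $f_v$ and equals $Q$ at $u=0$. This is a lifting, contrary to hypothesis. ∎

Put $n=n_D$ and $n'=n_{D-1}$, and let $\mathbf m$ be the column $(m_1,\dots,m_n)$. Multiply each element of a monomial basis of $\mathcal B_{D-1}$ by $\sum\Lambda_jy^{\beta_j}$, and express the product in the basis $(m_i)$. This gives an $n'\times n$ matrix $M(y)$ of forms over $\mathcal A$.

For $v\in S$, the matrix $M(f_v)$ has rank $n'$ by 3.4.1, and $M(f_v)\mathbf m=0$ by (3.3.1). In particular $n'<n$.

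The set $S$ is finite, since $\varphi(\xi)\ne0$. So we can complete $M(y)$ by an integer matrix $E$ with $n-n'$ rows, in such a way that the determinant $W(y)$ satisfies $W(f_v)\ne0$ for all $v\in S$. Cramer's rule gives
$$(3.4.2)\qquad W(f_v)\,m_i=\sum_{b=1}^{n-n'}\ \sum_{|\alpha|=\delta n'}\gamma_{ib\alpha}\,f_v^\alpha\,(E\mathbf m)_b .$$
The $\gamma_{ib\alpha}\in\mathcal A$ do not depend on $v$. By 3.3.2, each $\theta^{n'}\gamma_{ib\alpha}$ is a polynomial in $Z$ of degree $\le\delta Dn^2$. The point is that the index $b$ takes at most $rn/D$ values.

## 4. The auxiliary function. Proof of 3.1.1

An integer $T$ will tend to infinity, everything else being fixed. The terms $O(1)$ and $o(T)$ may depend on $K,\xi,Q,V,S$. The exponents implied by $\prec$ do not.

**4.1. Truncations.** Put $f_{\alpha,T}=(F^\alpha)_{<T}\big(\varphi(x(u))\big)\in\mathcal A$.

**LEMMA 4.1.1.** *For each $T\geq1$ there is a nonzero $\varpi_T\in\mathcal A$ such that, for all $\alpha$,*
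$$\varpi_Tf_{\alpha,T}=\sum_{\nu\in\{0,\dots,N\}^k}G_{\alpha\nu}(t)\,x(u)^\nu,\qquad G_{\alpha\nu}\in K[t],\quad\deg G_{\alpha\nu}\le N^{c_2}T.$$
*For $A\ge1$, the coefficients of the $G_{\alpha\nu}$ with $|\alpha|\le A$ form a family of height $\prec AT$.*

*Proof.* Choose $e$ such that $q^e\varphi$ is polynomial. The $q^{eT}(F^\alpha)_{<T}(\varphi)$ are polynomials in $x$ of degree $\le c'T$, with $c'$ an integer. By 1.2, their coefficients for $|\alpha|\le A$ form a family of height $\le cAT$.

For $x_i\notin t$, let $a_i(t)x_i^{e_i}$ be the leading term of $\Phi_i$ as a polynomial in $x_i$. Modulo $\Phi_i$, multiplication by $a_ix_i$ acts on $1,x_i,\dots,x_i^{e_i-1}$ by a matrix whose nonzero entries are, up to sign, coefficients of $\Phi_i$ in $K[t]$.

Hence, for $j\le c'T$, the element $a_i^{c'T}x_i^j$ has coordinates of degree $\le Nc'T$ and of $v$-adic norm $\le(2_v^{2kN}|\Phi_i|_v)^{c'T}$. We may take $\varpi_T=q^{eT}\prod_ia_i^{c'T}$. ∎

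**4.2. Construction.** The constant $c_2$ does not involve $D$. We now fix
$$\eta=\frac{\varepsilon}{8k},\qquad D=\Big\lceil2r\,[\mathcal A:K(t)]\,(3N^{c_2}/\eta)^s\Big\rceil .$$
Then $D\prec1$ by 3.2.1, and $n\prec1$ by 3.3.2.

**LEMMA 4.2.1.** *For large $T$ there is a nonzero vector $p=(p_1,\dots,p_n)\in K[t]^n$, of degree $\le\eta T$ in each variable, such that $h^*(p)\prec T$ and*
$$(4.2.2)\qquad\sum_{i,\alpha}p_i\,\gamma_{ib\alpha}\,f_{\alpha,T}=0\qquad(1\le b\le n-n').$$

*Proof.* Multiply (4.2.2) by $\varpi_T$ and use 4.1.1. The finitely many elements $\gamma_{ib\alpha}x(u)^\nu$ do not depend on $T$. Write them in a basis of $\mathcal A$ over $K(t)$, and clear denominators.

We obtain $(n-n')[\mathcal A:K(t)]$ linear relations to be satisfied by the $p_i$. Their coefficients are polynomials of degree $\le N^{c_2}T+O(1)$, of joint height $\prec T$. By 3.3.2 i), these relations amount to at most
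$$\frac{rn}{D}\,[\mathcal A:K(t)]\,(3N^{c_2}T)^s\le\frac12\,n(\eta T)^s$$
linear equations over $K$. There are at least $n(\eta T)^s$ unknowns, so Siegel's lemma applies. ∎

Our auxiliary function is
$$\Xi=\sum_ip_i\,m_i\in K[[u]].$$
It is nonzero, because the $m_i$ are linearly independent over $\mathcal A$. For $v\in S$, (3.4.2) and (4.2.2) give
$$(4.2.3)\qquad\theta^{n'}W(f_v)\,\Xi=\sum_{i,\alpha}p_i\,J_{i\alpha}(Z)\,(f_v^\alpha-f_{\alpha,T}).$$
Here the $J_{i\alpha}=\sum_b\theta^{n'}\gamma_{ib\alpha}(E\mathbf m)_b$ are polynomials in $Z$, independent of $T$. They and the $m_i$ have degree at most some $A\prec1$.

**4.3. Local estimates.** Given $0<\rho_v\le1$, let $\|\sum G_au^a\|_v$ be the sum of the $|G_a|_v\rho_v^{|a|}$ if $v$ is archimedean, and their supremum otherwise. This norm is submultiplicative, and upper bounds for it pass to $u$-adic limits. For vectors and matrices we take the maximum over the entries.

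Let $Z_L$ be the sum of the terms with $|a|\le L$ in the definition of $Z$. It agrees with $Z$ in degrees $\le L$.

**LEMMA 4.3.1.** *One can choose the $\rho_v$, almost all equal to $1$, so that*
$$\sum_vd_v\log\frac1{\rho_v}\prec h,\qquad\|\varphi(x(u))\|_v\le2_v|\varphi(\xi)|_v,\qquad\sum_vd_v\log^+\|Z_L\|_v\le cL\quad(L\ge1).$$

*Proof.* Let $H_v$ be the maximum of $1$, $|\xi|_v$, $|q(\xi)|_v^{-1}$, $|\varphi(\xi)|_v^{-1}$, and the absolute values of the coefficients of $q$ and $q^e\varphi$. Since $h\ge1$, we have $\sum d_v\log H_v\le ch$.

Suppose first that
$$(4.3.2)\qquad\|x(u)-\xi\|_v\le(2_vH_v)^{-c'},$$
with $c'$ large enough. Expanding at $\xi$, we find in turn
$$\|q(x(u))/q(\xi)-1\|_v\le 1/2_v,\qquad\|1/q(x(u))\|_v\le2_vH_v,\qquad\|\varphi(x(u))-\varphi(\xi)\|_v\le H_v^{-1}.$$
This gives the second assertion. Since $\deg P_a\le\kappa|a|$, the term of index $a$ in $Z$ has norm $\le|P_a|_v$. The third assertion then follows from Galochkin's condition.

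We obtain (4.3.2) by Eisenstein's argument. For $x_i\notin t$, write
$$\Phi_i(\tau+u,\xi_i+w)\Big/\frac{\partial\Phi_i}{\partial x_i}(\xi)=w-\Psi_i(u,w).$$
The polynomial $\Psi_i$ contains neither the monomial $1$ nor the monomial $w$. Put $M_v=2_v^{2k}\max_i(1,|\Psi_i|_v)$. The left side has height $\prec h$ and has a coefficient $1$, so $\sum d_v\log M_v\prec h$.

Now set
$$\omega_v=\min\big((2_vH_v)^{-c'},M_v^{-1}\big),\qquad\rho_v=\omega_v/M_v.$$
If $\|w\|_v\le\omega_v$, then $\|\Psi_i(u,w)\|_v\le M_v\max(\rho_v,\omega_v^2)\le\omega_v$. The series $x_i(u)-\xi_i$ is the $u$-adic limit of the iterates of $w\mapsto\Psi_i(u,w)$, starting at $0$. So it has norm $\le\omega_v$. For the coordinates in $t$, we have $\|u_j\|_v=\rho_v\le\omega_v$. ∎

Let $S'$ be the set of $v\in S$ for which
$$\chi_v=\log\frac{R_v}{2_v|\varphi(\xi)|_v}$$
is positive. Then $\sum_{v\in S'}d_v\chi_v\ge\varepsilon h-\log2$. For $v\in S'$, the series $F^\alpha$ has radius of convergence at least $R_v$, so
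$$(4.3.3)\qquad\log\|f_v^\alpha-f_{\alpha,T}\|_v\le-\chi_vT+o(T).$$

**4.4. Vanishing at $\xi$.**

**LEMMA 4.4.1.** *There are constants $c_3,c_4$ such that, if $h\ge N^{c_4}$, then $\operatorname{ord}\Xi>T/N^{c_3}$ for large $T$.*

*Proof.* Order the monomials in $u$ by degree, then lexicographically. Let $\zeta\in K^*$ be the first nonzero coefficient of $\Xi$, and suppose that it occurs in degree $\le T/N^{c_3}$.

For $v\in S'$, the first nonzero coefficient of the left side of (4.2.3) is $\zeta$ times a nonzero number independent of $T$. It occurs in degree $\le L$, where $L=T/N^{c_3}+O(1)$. Replacing $Z$ by $Z_L$ changes no coefficient of degree $\le L$.

At every place, the definition of $\Xi$ therefore gives
$$\log|\zeta|_v\le\log\|p\|_v+A\log^+\|Z_L\|_v+L\log\frac1{\rho_v}+O(1),$$
where the term $O(1)$ is zero for almost all $v$. For $v\in S'$, (4.2.3) and (4.3.3) give the same bound with $-\chi_vT+o(T)$ added. Substituting $t=\tau+u$ in $p$, we also have
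$$\sum_vd_v\log\|p\|_v\le h^*(p)+k\eta T(h+1)+o(T).$$

The product formula, with 4.2.1 and 4.3.1, now yields
$$\varepsilon hT\le N^cT+k\eta(h+1)T+N^chL+o(T),$$
where $c$ is independent of $c_3$ and $c_4$. The second term on the right is $\le\varepsilon hT/4$, by the choice of $\eta$. The first is $\le\varepsilon hT/4$ if $c_4$ is large enough. The third is $\le\varepsilon hT/4+O(1)$ if $c_3$ is large enough. This is impossible for large $T$. ∎

**4.5. End of the proof.** Complete $m_1,\dots,m_n$ to a basis $g$ of $\mathcal B_D$ over $K(t)$, and complete $p$ by zeros. This basis has $n[\mathcal A:K(t)]\prec1$ elements. It does not depend on $T$, and its span is stable under the $\partial_j$.

For large $T$, Lemmas 2.2.1 and 4.4.1 provide a nonzero $\Delta\in K[t]$ with
$$\sigma(\Delta)\prec T,\qquad\operatorname{ord}\Delta\ge\frac{T}{2N^{c_3}}.$$
By 2.1.1, $\tau$ is a zero of a nonzero polynomial of size $\le N^{c_5}$. Proposition 3.1.1 follows, with $c_1=\max(1,c_4,c_5)$. ∎

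## 5. Lifting and finiteness

**5.1. Proof of the lifting theorem.** Call a set of coordinates *$N$-dependent* if their values at $\xi$ satisfy a nonzero polynomial over $K$ of degree and height $\le N$. Let $N\ge2\delta/\varepsilon$, and let $t$ be a maximal set which is not $N$-dependent.

For each $x_i\notin t$ there is such a polynomial $\Phi(t,x_i)$ vanishing at $\xi$. Its leading coefficient in $x_i$ does not vanish at $\tau=t(\xi)$. So $\xi_i$ is a root of $\Phi(\tau,x_i)$ of finite multiplicity $j\ge1$. The polynomial
$$\Phi_i=\frac1{(j-1)!}\,\frac{\partial^{j-1}\Phi}{\partial x_i^{j-1}}$$
has height $\le2N$, and $\xi_i$ is a simple root of $\Phi_i(\tau,x_i)$. These polynomials define a subvariety $V$ of complexity $\le2N$.

If $t$ is empty, then $h\le k(N+\log2)$. Otherwise 3.1.1 leaves three possibilities: $h<(2N)^{c_1}$, or the relation lifts along $V$, or $t$ is $(2N)^{c_1}$-dependent.

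In the last case we start again, with $(2N)^{c_1}$ in place of $N$. The number of dependent sets has strictly increased, so this happens fewer than $2^k$ times. Starting from $N=2\delta/\varepsilon$, we reach i) or ii). ∎

**5.2. Proof of the finiteness theorem.** Consider the $K_0(x)$-span of $1$, the $g_i$ and all their derivatives. Choose from these series a basis $F$ containing $1,g_1,\dots,g_m$. By 1.3 c), $F$ solves a $G$-system. We take $\varphi=\mathrm{id}$, and we may assume $\varepsilon\le1$.

We put into $H$ the zero set of $q$, and all points of degree $\le d$ and height below a suitable bound. These are finite in number, by Northcott's theorem. For the remaining points, 1.2 gives $|\xi|_v<R_v$ and $m_{\{v\}}(\xi)\ge\frac{\varepsilon}{2d}h(\xi)$, and alternative i) is excluded.

A relation of degree $\le\delta$, homogenized into a form $Q$ of degree $\delta$, therefore lifts along a subvariety $V$ of bounded complexity. By Northcott's theorem again, the equations $\Phi_i$ range over a finite set, up to scalars. We add their zero sets to $H$. Only the case $V=\mathbb A^k$ remains.

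Let $\mathbb L$ be the algebraic closure of $K_0(x)$ in $K_0(x,F)$. The monomials of degree $\delta$ in $1,g_1,\dots,g_m$ are linearly independent over $\mathbb L$. Complete them to an $\mathbb L$-basis $(F^\beta)_{\beta\in B}$ of the span of all monomials of degree $\delta$ in $F$. Write the other monomials as
$$F^{\beta'}=\sum_{\beta\in B}e_{\beta'\beta}F^\beta,\qquad e_{\beta'\beta}\in\mathbb L.$$

Choose $0\ne q_1\in K_0[x]$ such that all the $q_1e_{\beta'\beta}$ are integral over $K_0[x]$, and add its zero set to $H$. Expansion at $\xi$ embeds $K_0(x,F)$ in $\Omega_v$. It sends the $e_{\beta'\beta}$ into the normal ring $K_v[[u]]$.

Since $K_0(x,F)/\mathbb L$ is regular, the basis remains independent over all algebraic functions. The coefficients of the lifting thus satisfy
$$\tilde Q_\beta=-\sum_{\beta'\notin B}\tilde Q_{\beta'}\,e_{\beta'\beta}\qquad(\beta\in B).$$
The form $Q$ involves only monomials indexed by $B$, so every $\tilde Q_{\beta'}$ vanishes at $\xi$. Hence $Q=0$, a contradiction. ∎

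**5.3. Proof of the two-point theorem.** On $X\times X$, the matrix $Y(x,x')$ solves the system
$$\partial Y/\partial x'_i=A_i(x')Y,\qquad\partial Y/\partial x_i=-YA_i(x).$$
This is the external tensor product of $(\Sigma)$ and its dual.

The dual is a $G$-system. Indeed, (1.2.1) gives
$$Y(x,x+q(x)w)^{-1}=\sum_aP_a(x+q(x)w)\Big(\frac{-q(x)\,w}{q(x+q(x)w)}\Big)^a,$$
and $q(x+q(x)w)/q(x)$ is a polynomial equal to $1$ at $w=0$. So the coefficients of degree $\le T$ in $w$ form a family of height $O(T)$. The tensor product is then a $G$-system too.

Let $\varphi$ have components $x^b(x_i'-x_i)/q(x)$, for $|b|\le\kappa$ and $1\le i\le k$. Every term $x^b\big((x'-x)/q(x)\big)^a$ with $|b|\le\kappa|a|$ is a product of $|a|$ such components. Fix one such expression for each term. Then $Y=F\circ\varphi$, where the coefficients of $F$ are those of the $P_a$. So $F$ consists of $G$-series, and the hypothesis of the theorem reads $|\varphi(\xi,\xi')|_v\le e^{-\varepsilon h(\xi,\xi')}$.

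We put the diagonal into $H$. Arguing as in 5.2, we need only exclude a lifting along the whole of $\mathbb A^{2k}$.

The function $\det Y(\xi,x')$ is analytic on a polydisc containing $\xi$ and $\xi'$, and equals $1$ at $\xi$. Its expansion at $\xi'$ is therefore nonzero, so $Y(\xi,x')$ is a fundamental matrix of $(\Sigma)$ there. Setting $x=\xi$ in a lifting would give a nonzero form, with algebraic functions as coefficients, vanishing at this matrix.

But over the algebraic closure of $K_v(x')$, the locus of a fundamental matrix is a coset of the identity component of the Galois group. That component contains $SL_\mu$, so the coset has dense image in $\mathbb P(M_\mu)$. This is a contradiction. ∎

**5.4. Remarks and perspectives.**

a) Exceptional subvarieties do occur, and their complexity must grow with $1/\varepsilon$. Take $f=(1,\log(1+x_1),\log(1+x_2))$ and $\xi=(1/b,(1+1/b)^n-1)$. As $b\to\infty$, the ratio $m_{\{\infty\}}(\xi)/h(\xi)$ tends to $1/n$. These points are dense in the curve $1+x_2=(1+x_1)^n$, which carries a linear relation and has degree $n$. I have made no attempt to optimize the exponent $c$.

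b) For $k=1$, the total proximity of a point to the origin is comparable to its height. For $k\ge2$ it behaves like the logarithm of a greatest common divisor. The hypothesis $m_S(\xi)\ge\varepsilon h(\xi)$ is then a real condition, even for global relations, and an application to unlikely intersections would have to supply it.

c) The proof uses the bound $O(T)$ in the definition of $G$-series. It does not apply as it stands to $G$-functions in Siegel's wider sense, and it says nothing about Conjecture 2.3.1 of [A2].
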